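\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Constant section and constant brightness]{Convex bodies of constant section \\ and constant brightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many convex bodies have central sections of constant area, and many have orthogonal projections of constant area. We prove that in $\mathbb R^3$ only a Euclidean ball has both properties. The two areas are not assumed to be equal, and no symmetry or smoothness is required. This answers the three-dimensional, central-section form of a question of Bonnesen. In $\mathbb R^n$ we reach the same conclusion for bodies lying in an explicit spherical shell.
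\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a convex body in $\mathbb R^n$, $n\ge 3$. Unless stated otherwise, the origin is an interior point of every body we consider. The {\it radial function} and the {\it support function} of $K$ are
\begin{align*}
\rho_K(\xi)=\max\{a\ge 0: a\xi\in K\},\qquad h_K(\xi)=\max_{y\in K}\langle y,\xi\rangle,\qquad \xi\in S^{n-1}.
\end{align*}
The {\it intersection body} $IK$ and the {\it projection body} $\Pi K$ are given by
\begin{align*}
\rho_{IK}(\xi)=\vol_{n-1}(K\cap\xi^\perp),\qquad h_{\Pi K}(\xi)=\vol_{n-1}(K|\xi^\perp),
\end{align*}
where $K|\xi^\perp$ is the orthogonal projection of $K$ onto the hyperplane $\xi^\perp$. The body $K$ has {\it constant section} if the first of these functions is constant, and {\it constant brightness} if the second one is.

By theorems of Funk and Aleksandrov, an origin-symmetric body with either property is a ball. Without symmetry, each property leaves a great deal of freedom. Adding a small smooth odd function to $\rho^{n-1}$ of a ball preserves constant section, and non-spherical bodies of constant brightness go back to Blaschke. See \cite{G} for these facts and their history.

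Between sections and projections lies the {\it maximal section function}
\begin{align*}
m_K(\xi)=\max_{t\in\mathbb R}\vol_{n-1}\big(K\cap(\xi^\perp+t\xi)\big),
\end{align*}
which satisfies $\rho_{IK}\le m_K\le h_{\Pi K}$. Makai, Martini and \'Odor \cite{MMO} showed that equality on the left detects symmetry.

\begin{theorem}[Makai, Martini and \'Odor]\label{MMO}
If $m_K=\rho_{IK}$, then $K=-K$.
\end{theorem}

Stephen and Yaskin \cite{SY} proved a stability version of this theorem. For bodies that are not symmetric, the basic question goes back to Bonnesen in 1926 (see \cite{K}): what do $m_K$ and $h_{\Pi K}$ together say about $K$? In particular, is $K$ a ball if both are constant? Gardner, Ryabogin, Yaskin and Zvavitch \cite{GRYZ} showed that $m_K$ alone does not determine $K$. Nazarov, Ryabogin and Zvavitch showed that in even dimensions the pair of functions does not determine $K$ either \cite{NRZ1}, and that in all dimensions $n\ge3$ there are non-spherical bodies with constant $m_K$ \cite{NRZ2}. The closest positive result concerns a companion problem. In 1926 Nakajima proved that a smooth body of constant width and constant brightness in $\mathbb R^3$ is a ball, and Howard \cite{H} removed the smoothness assumption.

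In this paper we settle the three-dimensional case of Bonnesen's question on constant data when the sections are taken through a fixed point.

\begin{theorem}\label{Main_1}
Let $K$ be a convex body in $\mathbb R^3$ of constant section and constant brightness. Then $K$ is a Euclidean ball centred at the origin.
\end{theorem}

\begin{remark}
If the two constants are equal, the conclusion follows at once from Theorem \ref{MMO} and Funk's theorem. The problem is to exclude bodies whose projections are larger than their sections by a fixed factor. Linearization does not do this, even near the ball, because every odd perturbation of the ball satisfies both conditions to first order. We know of no earlier proof of Theorem \ref{Main_1}, even for smooth bodies.
\end{remark}

Theorem \ref{Main_1} has an affine form, and it is stable in the radial metric.

\begin{corollary}\label{Cor}
Let $K$ be a convex body in $\mathbb R^3$, and let $B$ be the unit ball.

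\textup{(a)} If $IK$ and $\Pi K$ are dilates of the same ellipsoid, then $K$ is an ellipsoid centred at the origin.

\textup{(b)} For all $0<r\le R$ and $\eta>0$ there is $\delta>0$ with the following property. If $rB\subset K\subset RB$, and each of the functions $\rho_{IK}$ and $h_{\Pi K}$ has oscillation at most $\delta$, then $\rho_K$ has oscillation at most $\eta$.
\end{corollary}

In an arbitrary dimension we prove the following.

\begin{theorem}\label{Main_2}
Let $K$ be a convex body in $\mathbb R^n$, $n\ge3$, of constant section and constant brightness. If
\begin{align*}
\left(\frac{\max\rho_K}{\min\rho_K}\right)^{n-1}\le\sqrt n-\frac12,
\end{align*}
then $K$ is a Euclidean ball centred at the origin.
\end{theorem}

\begin{remark}
We do not remove the restriction in Theorem \ref{Main_2} when $n\ge4$. Nor does our method settle the question for maximal sections, since it relies on the sections having a common point.
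\end{remark}

The theorems are proved in Section 4, using the lemmas of Section 3. The idea is as follows. Constant section relates the curvatures of $\partial K$ at the two ends of a chord through the origin. Constant brightness relates the curvatures at two points with opposite normals. We apply these two relations in succession, starting where the ratio of the curvature function to $h_K^{n-1}$ is nearly largest. This maximum principle bounds the difference between brightness and section from below, in terms of the largest ratio. An energy estimate bounds the same difference from above, and the two bounds are incompatible. In $\mathbb R^3$ the upper bound is sharpened by the level set method of Talenti \cite{T}. As in \cite{H}, the hypotheses themselves provide enough regularity to work with curvature almost everywhere.

\section{Preliminaries}

Throughout, $d=n-1$, and $\kappa_d$ is the volume of the unit ball in $\mathbb R^d$. We write $dx$ or $d\xi$ for spherical Lebesgue measure on $S^{n-1}$, and $\sigma$ for its normalization to a probability measure. The spherical gradient and Laplacian are $\nabla_o$ and $\Delta_o$. We put $a_+=\max\{a,0\}$.

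The {\it surface area measure} $S_K$ assigns to a Borel set $E\subset S^{n-1}$ the area of the set of boundary points of $K$ having an outer normal in $E$. We have
\begin{align*}
\rho_{IK}(\xi)=\frac1d\int_{S^{n-1}\cap\xi^\perp}\rho_K^d(x)\,dx,\qquad
h_{\Pi K}(\xi)=\frac12\int_{S^{n-1}}|\langle\xi,\eta\rangle|\,dS_K(\eta).
\end{align*}
The first transform is injective on even continuous functions, and the second on even measures; see \cite[Appendix C]{G}. Comparison with a ball gives the following classical statement.

\begin{theorem}[Funk; Aleksandrov]\label{FA}
Suppose that $\rho_{IK}\equiv\kappa_d$ and $h_{\Pi K}\equiv P\kappa_d$ for some $P>0$. Then $F:=\rho_K^d$ satisfies
\begin{align}\label{section}
F(x)+F(-x)=2,\qquad x\in S^{n-1}.
\end{align}
The measure $S_K$ has a density $f$ with respect to $d\xi$, and
\begin{align}\label{brightness}
f(\xi)+f(-\xi)=2P\qquad\text{for almost every }\xi\in S^{n-1}.
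\end{align}
\end{theorem}

The density $f$ is the {\it curvature function} of $K$. It exists because $S_K$ is non-negative and its even part is $P\,d\xi$.

Let $N(x)=\|x\|_K$ be the Minkowski functional, so that $N=1/\rho_K$ on the sphere. Suppose that $N$ is of class $C^{1,1}$ away from the origin, that is, its gradient is locally Lipschitz. For $x\in S^{n-1}$, let $\nu(x)=\nabla N(x)/|\nabla N(x)|$ be the outer unit normal at the point $\rho_K(x)x$. The map $\nu:S^{n-1}\to S^{n-1}$ is Lipschitz and onto. Put
\begin{align*}
U=-\log\rho_K,\qquad s(x)=\frac1{\langle x,\nu(x)\rangle}=\sqrt{1+|\nabla_oU(x)|^2}.
\end{align*}
Then the area element of $\partial K$ is $\rho_K^d\,s\,dx$, and
\begin{align}\label{support}
h_K(\nu(x))=\frac{\rho_K(x)}{s(x)}.
\end{align}

At almost every $x\in S^{n-1}$ the Hessian $D^2N(x)$ exists, is positive semidefinite, and annihilates $x$. Its restriction $M(x)$ to $x^\perp$ has trace $\Delta_oN+dN$. The Gauss curvature $\mathcal K(x)$ of $\partial K$ at $\rho_K(x)x$ is
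\begin{align}\label{gauss}
\mathcal K(x)=s(x)^{-d-2}\det M(x).
\end{align}
Indeed, the second fundamental form at this point is the restriction to $\nu(x)^\perp$ of $D^2N(\rho_K(x)x)/|\nabla N(x)|=D^2N(x)/s(x)$. Replacing $x^\perp$ by $\nu(x)^\perp$ multiplies the determinant by $\langle x,\nu(x)\rangle^2$. The Jacobian of $\nu$ equals $\mathcal K\rho_K^d\,s$.

Finally, we use two standard inequalities. An odd Lipschitz function $\varphi$ on $S^{n-1}$ satisfies the Poincar\'e inequality
\begin{align}\label{poincare}
d\int\varphi^2\,d\sigma\le\int|\nabla_o\varphi|^2\,d\sigma .
\end{align}
On $S^2$, the isoperimetric inequality says that a set $E$ has perimeter at least $4\pi\sqrt{\sigma(E)(1-\sigma(E))}$.

\section{Auxiliary Results}

In this section $K$ satisfies the hypotheses of Theorem \ref{FA} and is {\it not} the unit ball. We keep the notation $F,f,P$, and set
\begin{align*}
r=\min\rho_K,\qquad \Omega=\{x\in S^{n-1}:F(x)<1\}.
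\end{align*}
By (\ref{section}), we have $r<1$, $\max F=2-r^d$, and $0<\sigma(\Omega)\le1/2$.

\begin{lemma}\label{regularity}
The Minkowski functional of $K$ is of class $C^{1,1}$ away from the origin. Images and preimages of null sets under $\nu$ are null sets, and $f(\nu(x))\,\mathcal K(x)=1$ for almost every $x$.
\end{lemma}

\begin{proof}
Extend $F$ to $\mathbb R^n\setminus\{0\}$ as $N^{-d}$. For each $x\neq0$ there is a linear function $\ell\le N$ with $\ell(x)=N(x)$. Near $x$ the function $\ell^{-d}$ touches $F$ from above, and its second derivatives are bounded locally uniformly in $x$. Thus $F$ is locally semiconcave. Since $F(x)=2|x|^{-d}-F(-x)$, it is also locally semiconvex. A function with both properties is of class $C^{1,1}$ \cite[Corollary 3.3.8]{CS}. Hence so is $N$.

The Lipschitz map $\nu$ sends null sets to null sets. Preimages of null sets are null because $S_K$ is absolutely continuous. Let $E_0$ be the null set of directions at which $h_K$ is not differentiable. Every other direction is normal to $K$ at exactly one point. So, for every Borel set $A$ disjoint from the null set $\nu^{-1}(E_0)$, the area formula gives
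\begin{align*}
\int_AFs\,dx=S_K(\nu(A))=\int_{\nu(A)}f\,d\xi=\int_Af(\nu(x))\,\mathcal KFs\,dx .
\end{align*}
This proves the last assertion.
\end{proof}

In particular, the Laplacians of $F$ and $U$ are bounded functions, and we may integrate by parts against Lipschitz functions. The main quantities in the proof are
\begin{align*}
z(x)=\frac{f(\nu(x))}{h_K(\nu(x))^d}\qquad\text{and}\qquad
Z=\esssup_{\{\xi:\,h_K(\xi)<1\}}\frac{f(\xi)}{h_K(\xi)^d}.
\end{align*}
Since $f\le2P$ and $h_K\ge r$, the number $Z$ is finite. By (\ref{support}) and Lemma \ref{regularity},
\begin{align}\label{basic}
F\ge r^ds^d\ \text{ everywhere},\qquad z\le Z\ \text{ almost everywhere in }\Omega .
\end{align}

\begin{lemma}\label{laplace}
Almost everywhere on $S^{n-1}$ we have
\begin{align}
-\Delta_oU&\le d-1+s^2-d\,z^{-1/d}s^{2n/d},\label{lapU}\\
\frac{\Delta_oF}{dF}&\le ns^2-1-d\,z^{-1/d}s^{2n/d}\le z-1.\label{lapF}
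\end{align}
Almost everywhere on the set $\{z\le1\}$ we also have
\begin{align}\label{lapF2}
\Delta_oF\le d^2\big(1-z^{-1/d}\big)F.
\end{align}
\end{lemma}

\begin{proof}
By (\ref{support}), (\ref{gauss}) and Lemma \ref{regularity},
\begin{align*}
\det(M/N)=\rho_K^d\,\mathcal K\,s^{d+2}=z^{-1}s^{2n}.
\end{align*}
The trace of $M/N$ is $\Delta_oU+|\nabla_oU|^2+d=\Delta_oU+s^2+d-1$. The arithmetic-geometric mean inequality for the eigenvalues of $M/N$ now gives (\ref{lapU}). Since $F=e^{-dU}$,
\begin{align*}
\frac{\Delta_oF}{dF}=-\Delta_oU+d(s^2-1),
\end{align*}
and the first inequality in (\ref{lapF}) follows. The second is the arithmetic-geometric mean inequality for the number $z$ and $d$ copies of $z^{-1/d}s^{2n/d}$.

If $z\le1$, the middle expression in (\ref{lapF}) is non-increasing in $s\ge1$. Its value at $s=1$ gives (\ref{lapF2}).
\end{proof}

We first estimate $P$ from above.

\begin{lemma}\label{energy}
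We have $Z>1$ and
\begin{align*}
P-1\le\int_\Omega\frac{F}{2-F}\,|\nabla_oU|^2\,d\sigma\le\frac{(Z-1)^2}{2dZ}.
\end{align*}
\end{lemma}

\begin{proof}
The function $\varphi=1-F$ is odd and not identically zero, and $|\varphi|<1$. Put
\begin{align*}
E=\int\frac{|\nabla_o\varphi|^2}{1-\varphi^2}\,d\sigma=2d^2\int_\Omega\frac{F}{2-F}\,|\nabla_oU|^2\,d\sigma>0 .
\end{align*}
Computing the surface area of $K$ in two ways, we get $P=\int f\,d\sigma=\int Fs\,d\sigma$. Also $\int F\,d\sigma=1$ and $s-1\le|\nabla_oU|^2/2$. Therefore
\begin{align*}
P-1\le\frac1{2d^2}\int\frac{|\nabla_o\varphi|^2}{1-\varphi}\,d\sigma=\frac{E}{2d^2},
\end{align*}
where in the last step we averaged over $x$ and $-x$. This is the first inequality.

By (\ref{basic}) and (\ref{lapF}), we have $-\Delta_o\varphi\le d(Z-1)(1-\varphi)$ in $\Omega=\{\varphi>0\}$. Multiply by $\artanh\varphi_+$ and integrate by parts to obtain
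\begin{align*}
\frac E2\le d(Z-1)\int_\Omega(1-\varphi)\artanh\varphi\,d\sigma .
\end{align*}
In particular, $Z>1$. Let $u=(\int\varphi^2\,d\sigma)^{1/2}$. Since $\artanh t\le t/(1-t^2)$ for $0\le t<1$, Jensen's inequality and (\ref{poincare}) give
\begin{align*}
du^2\le E\le d(Z-1)\int\frac{|\varphi|}{1+|\varphi|}\,d\sigma\le d(Z-1)\frac u{1+u}.
\end{align*}
Hence $u\le Z-1$, and consequently $E\le d(Z-1)^2/Z$.
\end{proof}

The next lemma is the core of the paper. It estimates $P$ from below. Let $c=n/(2d)$, and define on $\Omega$ the functions
\begin{align*}
Y=(Z-1)F,\qquad D=\frac{(\Delta_oF)_+}{d},\qquad
G=\max\left\{Y-D,\ \frac{cY^2}{2-F+cY}\right\}.
\end{align*}
By (\ref{basic}) and (\ref{lapF}), we have $D\le Y$ almost everywhere in $\Omega$.

\begin{lemma}\label{keylemma}
We have $2(P-1)\ge\essinf_\Omega G$.
\end{lemma}

\begin{proof}
Let $\xi\in S^{n-1}$ satisfy $h_K(\xi)<1$, and choose $x\in S^{n-1}$ with $\nu(-x)=-\xi$. By Lemma \ref{regularity}, for almost every such $\xi$ the points $x$ and $-x$ avoid any prescribed null set. We may therefore use at $\xi$, $x$ and $-x$ all the relations that hold almost everywhere.

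Put $b=h_K(-\xi)^d$. By (\ref{support}), $b\le F(-x)$. Since $h_K\ge\rho_K$, equation (\ref{section}) gives
\begin{align}\label{chain}
h_K(\xi)^d\ge F(\xi)=2-F(-\xi)\ge2-b\ge F(x).
\end{align}
In particular, $x\in\Omega$. Below, $Y$, $D$ and $G$ are evaluated at $x$. Set
\begin{align*}
y=\frac{D}{dF(-x)},\qquad \zeta=(1+y)^{-d}\le1 .
\end{align*}

We claim that $z(-x)\ge\zeta$. This is clear if $z(-x)\ge1$. Otherwise we use (\ref{lapF2}) at $-x$. By (\ref{section}) the function $\Delta_oF$ is odd, so
\begin{align*}
-dD\le-\Delta_oF(x)=\Delta_oF(-x)\le d^2\big(1-z(-x)^{-1/d}\big)F(-x).
\end{align*}
This says that $z(-x)^{-1/d}\le1+y$, and the claim follows.

Thus $f(-\xi)=z(-x)\,b\ge\zeta b$. We now use (\ref{brightness}) and (\ref{chain}), and then the inequalities $Z>\zeta$ and $b\le F(-x)$:
\begin{align}\label{step}
\begin{split}
f(\xi)-Zh_K(\xi)^d&\le2P-\zeta b-Z(2-b)\\
&\le2P-\zeta F(-x)-ZF(x)\\
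&=2(P-1)-Y+(1-\zeta)F(-x).
\end{split}
\end{align}
Bernoulli's inequality $(1+t)^{n/2}\ge1+nt/2$ gives
\begin{align*}
1-\zeta=d\int_0^y\frac{dt}{(1+t)^n}\le d\int_0^y\frac{dt}{(1+nt/2)^2}=\frac{d\cdot y}{1+ny/2}.
\end{align*}
Since $D\le Y$, it follows that
\begin{align*}
(1-\zeta)F(-x)\le\frac{DF(-x)}{F(-x)+cD}\le\min\left\{D,\ \frac{YF(-x)}{F(-x)+cY}\right\}=Y-G .
\end{align*}
Substituting this into (\ref{step}), we find that
\begin{align*}
f(\xi)-Zh_K(\xi)^d\le2(P-1)-\essinf_\Omega G
\end{align*}
for almost every $\xi$ with $h_K(\xi)<1$. By the definition of $Z$, the essential supremum of the left side over these $\xi$ is zero.
\end{proof}

In the rest of this section $n=3$, so that $d=2$ and $c=3/4$. We write
\begin{align*}
w=Z^{-1/2},\qquad k=1-w\in(0,1).
\end{align*}
When $Z$ is not too large, Talenti's method controls both $r$ and $P$.

\begin{lemma}\label{talenti}
Let $n=3$ and $Z\le9$. Then
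\begin{align*}
r^2\ge0.88\,w^2\qquad\text{and}\qquad 2(P-1)\le\frac{1.55\,k^2}{1+4k/3}.
\end{align*}
\end{lemma}

\begin{proof}
Since $w\ge1/3$, the function $1+s^2-2ws^3$ is non-increasing for $s\ge1$. By (\ref{basic}) and (\ref{lapU}),
\begin{align}\label{poisson}
-\Delta_oU\le2k\qquad\text{almost everywhere in }\Omega=\{U>0\}.
\end{align}
For $\lambda\ge0$, let $m(\lambda)=\sigma(\{U>\lambda\})$; thus $m(0)\le1/2$. Testing (\ref{poisson}) against $\min\{(U-\lambda)_+,\delta\}$, where $\delta>0$, gives
\begin{align*}
\int_{\{\lambda<U\le\lambda+\delta\}}|\nabla_oU|^2\,d\sigma\le2k\delta\,m(\lambda).
\end{align*}
By the isoperimetric inequality, the coarea formula and the Cauchy--Schwarz inequality,
\begin{align*}
\int_\lambda^{\lambda+\delta}\sqrt{m(t)(1-m(t))}\,dt
&\le\int_{\{\lambda<U\le\lambda+\delta\}}|\nabla_oU|\,d\sigma\\
&\le\sqrt{2k\delta\,m(\lambda)\big(m(\lambda)-m(\lambda+\delta)\big)} .
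\end{align*}
Divide by $\delta$ and let $\delta\to0$. We obtain $-m'\ge(1-m)/(2k)$ for almost every $\lambda\in(0,\max U)$. The function $\log(1-m)$ is non-decreasing, so integration yields
\begin{align*}
m(\lambda)\le1-\tfrac12e^{\lambda/(2k)},\qquad0\le\lambda<\max U.
\end{align*}
Consequently,
\begin{align}\label{levels}
\max U\le2k\log2,\qquad \int U_+\,d\sigma=\int_0^\infty m(\lambda)\,d\lambda\le k(2\log2-1).
\end{align}

The first bound says that $r\ge4^{-k}$. The minimum of $4^{-k}/(1-k)$ over $k<1$ is $(e\log4)/4>0.94$, so $r^2\ge0.88\,w^2$.

Next, let $\psi(\lambda)=\frac12\log(2-e^{-2\lambda})$ for $\lambda\ge0$. This function is increasing and concave, $\psi(0)=0$, and $\psi'(U)=F/(2-F)$ in $\Omega$. Use Lemma \ref{energy}, test (\ref{poisson}) against $\psi(U_+)$, and apply Jensen's inequality on a set of measure $1/2$ containing $\Omega$. This gives
\begin{align*}
P-1\le\int_\Omega\psi'(U)|\nabla_oU|^2\,d\sigma\le2k\int\psi(U_+)\,d\sigma\le k\,\psi\left(2\int U_+\,d\sigma\right).
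\end{align*}
Since $4(2\log2-1)<1.55$, it follows from (\ref{levels}) that
\begin{align*}
2(P-1)\le k\log(2-e^{-\tau}),\qquad\tau=1.55\,k.
\end{align*}
Finally, the inequalities $1-e^{-\tau}\le2\tau/(2+\tau)$ and $\log(1+t)\le t/\sqrt{1+t}$, $t\ge0$, give
\begin{align*}
\log(2-e^{-\tau})\le\frac{\tau}{\sqrt{1+2\tau+3\tau^2/4}}\le\frac{1.55\,k}{1+4k/3}. &\qedhere
\end{align*}
\end{proof}

For large $Z$, two elementary comparisons of projections are enough.

\begin{lemma}\label{apriori}
Let $n=3$. Then $r>0.3$ and $2(P-1)\le\min\{0.82,\ 1.81\,r\}$.
\end{lemma}

\begin{proof}
Choose $x_0\in S^2$ with $\rho_K(x_0)=r$. The body $K$ lies in the half-space $\{\langle\cdot,x_0\rangle\le r\}$ and in the centred ball of radius $R=\sqrt{2-r^2}$. Its projection onto a plane containing $x_0$ is therefore covered by a half-disc of radius $R$ and an $r\times2R$ rectangle. Hence
\begin{align}\label{upperP}
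P\le\frac{R^2}2+\frac{2rR}\pi\le1+0.901\,r-\frac{r^2}2 .
\end{align}
Thus $2(P-1)\le1.802\,r-r^2\le0.901^2$, which proves the second assertion.

Now let $a\in(0,1)$ satisfy $a^2=r/\sqrt2$, and let $x\in S^2$ be any point with $\langle x,x_0\rangle=-a$. Then $\rho_K(-x)\le r/a$, so $F(x)\ge2-\sqrt2\,r$ by (\ref{section}). The projection of $\rho_K(x)x$ onto $x_0^\perp$ has squared length
\begin{align*}
F(x)(1-a^2)\ge(\sqrt2-r)^2.
\end{align*}
So $K|x_0^\perp$ contains a disc of radius $\sqrt2-r$, and $P\ge(\sqrt2-r)^2$. Together with (\ref{upperP}), this gives $1-3.73\,r+1.5\,r^2\le0$. The left side is positive on $[0,0.3]$.
\end{proof}

\section{Proofs of the Main Results}

In the proofs of both theorems we dilate $K$ so that $\rho_{IK}\equiv\kappa_d$, and we suppose that $K$ is not the unit ball. We then show that $\essinf_\Omega G>2(P-1)$, which contradicts Lemma \ref{keylemma}. Note that $cY^2/(2-F+cY)$ is an increasing function of $Y$ and of $F$.

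\begin{proof}[Proof of Theorem \ref{Main_1}]
By (\ref{basic}) and (\ref{lapF}), almost everywhere in $\Omega$ we have
\begin{align*}
\frac{\Delta_oF}{2F}\le g(s):=3s^2-1-2ws^3.
\end{align*}
The function $g$ increases on $[1,1/w]$, and $g(1)=2k>0$. Put $v=ws$. Wherever $v\le1$, we therefore have $D\le Fg(s)$ and
\begin{align}\label{first}
G\ge Y-D\ge F\big(Z-3s^2+2ws^3\big)=FZ(1-v)^2(1+2v).
\end{align}

{\it Case 1: $Z\le9$.} Here $0<k\le2/3$. By Lemma \ref{talenti}, it suffices to prove that almost everywhere in $\Omega$,
\begin{align}\label{goal}
G\ge\frac{1.56\,k^2}{1+4k/3}.
\end{align}
The same lemma and (\ref{basic}) give
\begin{align}\label{Fv}
F\ge r^2s^2\ge0.88\,v^2,\qquad v\ge w=1-k .
\end{align}

Consider first a point where $v\le1-0.8k$. By (\ref{Fv}), $FZ\ge0.88$. So (\ref{first}) gives
\begin{align*}
G\ge0.88\cdot0.64\,k^2(3-2k).
\end{align*}
For $k\le2/3$ we have $(3-2k)(1+4k/3)\ge3$. Since $0.88\cdot0.64\cdot3>1.68$, inequality (\ref{goal}) holds at this point.

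Now consider a point where $v\ge1-0.8k$. By (\ref{Fv}),
\begin{align*}
2-F\le2-0.88(1-0.8k)^2\le1.12+1.408\,k-0.56\,k^2 .
\end{align*}
Since $Z-1=k(2-k)/(1-k)^2$, we also have
\begin{align*}
\frac{Y}{0.88\,k}&\ge(2-k)\left(1+\frac{0.2k}{1-k}\right)^2\ge(2-k)\left(1+\frac{0.4k}{1-k}\right)\\
&=2-0.6k+\frac{0.4k}{1-k}\ge2-0.2k+0.4k^2\ge1.975 .
\end{align*}
Thus $Y\ge1.73\,k$, and
\begin{align*}
G\ge\frac{\frac34Y^2}{2-F+\frac34Y}\ge\frac{2.24\,k^2}{1.12+2.71\,k-0.56\,k^2}.
\end{align*}
This implies (\ref{goal}), because
\begin{align*}
2.24\Big(1+\frac{4k}3\Big)-1.56\big(1.12+2.71\,k-0.56\,k^2\big)\ge0.49-1.25\,k+0.87\,k^2,
\end{align*}
and the quadratic on the right has negative discriminant.

{\it Case 2: $Z>9$.} By Lemma \ref{apriori}, it suffices to prove that $G\ge\min\{0.92,\,2r\}$ almost everywhere in $\Omega$.

At a point where $F\ge1/4$, we have $Y\ge2$, and so
\begin{align*}
G\ge\frac{3}{7/4+3/2}>0.92 .
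\end{align*}

At a point where $F<1/4$, we have $s^2\le F/r^2<4$, since $r>0.3$. In particular $v<1$, and (\ref{first}) applies. The function $Z\mapsto Z+2s^3Z^{-1/2}$ increases for $Z\ge s^2$. Hence
\begin{align*}
G\ge r^2p(s),\qquad p(s)=s^2\Big(9-3s^2+\frac23s^3\Big).
\end{align*}
The quotient $p'(s)/s=18-12s^2+\frac{10}3s^3$ decreases on $[1,2]$, so $p$ attains its minimum over this interval at an endpoint. As $p(1)=20/3$ and $p(2)=28/3$, we conclude that $G\ge20r^2/3>2r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main_2}]
Let $\Lambda=\max F/\min F$. The hypothesis implies $\Lambda(1+\Lambda)<n$. By (\ref{section}), we have $F\ge r^d=2/(1+\Lambda)$ and $2-F\le\Lambda r^d$. Since $c\le1\le\Lambda$, throughout $\Omega$ we get
\begin{align*}
G\ge\frac{c\,r^d(Z-1)^2}{\Lambda+c(Z-1)}\ge\frac{c\,r^d(Z-1)^2}{\Lambda Z}
=\frac{n}{\Lambda(1+\Lambda)}\cdot\frac{(Z-1)^2}{dZ}.
\end{align*}
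By Lemma \ref{energy}, the right side is strictly greater than $2(P-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
(a) For $T\in GL(3)$ we have $I(TK)=|\det T|\,T^{-t}IK$ and $\Pi(TK)=|\det T|\,T^{-t}\Pi K$; see \cite{G}. Choose $T$ so that both bodies are balls. Then $TK$ is a centred ball by Theorem \ref{Main_1}.

(b) Suppose the statement fails for some $r$, $R$ and $\eta$. Then there are convex bodies $rB\subset K_j\subset RB$ such that the oscillations of $\rho_{IK_j}$ and $h_{\Pi K_j}$ tend to zero, while that of $\rho_{K_j}$ exceeds $\eta$. By Blaschke's selection theorem, a subsequence converges to a convex body $K\supset rB$. Along it, the functions $\rho_{K_j}$, $\rho_{IK_j}$ and $h_{\Pi K_j}$ converge uniformly. So $K$ has constant section and constant brightness, but $\rho_K$ is not constant. This contradicts Theorem \ref{Main_1}.
\end{proof}

\end{document}
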